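\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\del{\partial}
\def\GH{\mathrm{GH}}
\def\HZ{\mathrm{HZ}}
\def\SH{\mathrm{SH}}
\def\CZ{\mathrm{CZ}}
\def\spec{\mathrm{Spec}}
\def\inte{\mathrm{int}\,}
\def\vol{\mathrm{vol}}

\begin{document}
\pagestyle{plain}

\title{The Hofer-Zehnder capacity of star-shaped toric domains and lattice width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any star-shaped toric domain in $\C^n$ with convex moment image, we show that the Hofer-Zehnder capacity lies between one half of the lattice width of the moment image and the lattice width itself. Using this result, we find for every $n \ge 2$ star-shaped domains whose Hofer-Zehnder capacity is not the action of any closed characteristic, and is smaller than the first Gutt-Hutchings capacity and the symplectic homology capacity by an arbitrarily large factor.
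\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $n \ge 2$, and equip $\C^n$ with its standard symplectic form. We call a compact domain $X \subset \C^n$ star-shaped if its interior contains the origin and its boundary is smooth and transverse to the radial vector field. Then $\del X$ carries a Reeb flow. Let $\spec(X)$ be the set of actions (that is, periods) of its closed orbits, multiple covers included.

Let us call a capacity $c$ \emph{spectral} if $c(X) \in \spec(X)$ for every star-shaped $X$. Examples are the Ekeland-Hofer capacities \cite{EH}, the Gutt-Hutchings capacities $c^\GH_k$ \cite{GH}, and the symplectic homology capacity $c_\SH$. The last one agrees with Viterbo's capacity on such domains \cite{Hermann2}. The Hofer-Zehnder capacity $c_\HZ$ \cite{HZ} has a different kind of definition: it is the largest oscillation of a Hamiltonian without fast periodic orbits. When $X$ is convex, $c_\HZ(X)$, $c^\GH_1(X)$, $c_\SH(X)$ and the first Ekeland-Hofer capacity are all equal to $\min \spec(X)$; see \cite{GHR} and the references there. These capacities also agree on monotone toric domains \cite{GHR, CGH}.

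For a general star-shaped domain one knows
\[
\min \spec(X) \le c_\HZ(X) \le c_\SH(X) \le e(X),
\]
where $e$ is the displacement energy. Hermann \cite{Hermann1} showed that the Gromov width can be much smaller than the last two quantities. See \cite{CHLS, Ginzburg, Hermann2} for comparisons of these invariants. To the author's knowledge, two basic questions have remained open. Is $c_\HZ$ spectral? Is it equal, or at least comparable, to $c^\GH_1$ or $c_\SH$ on star-shaped domains?

In this note we answer both questions in the negative, for every $n \ge 2$. For any $L \ge 10$ we find a star-shaped toric domain $X \subset \C^n$ such that
\[
c_\HZ(X) = 5 \notin \spec(X), \qquad c^\GH_1(X),\ c_\SH(X),\ e(X) \ge L.
\]
In particular $c_\HZ$ differs from every spectral capacity, including the first Ekeland-Hofer capacity. This follows from a general estimate. If the moment image $\Omega$ of a star-shaped toric domain $X_\Omega$ is convex, then
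\[
\frac{1}{2} w(\Omega) \le c_\HZ(X_\Omega) \le w(\Omega),
\]
where $w$ denotes the lattice width. The upper bound does not need convexity.

Like Irie \cite{Irie}, we study a toric domain one lattice vector $m$ at a time, through the linear function $A_m(x)=\langle m,x \rangle$ on the moment space. His chain complex has summands for vectors $m$ whose entries have mixed signs, but his formulas for capacities involve only vectors with nonnegative entries. We show that the mixed vectors are the ones which separate $c_\HZ$ from the spectral capacities. Roughly speaking, a spectral capacity selects one critical value of one function $A_m$, while $c_\HZ$ can be the sum of the critical values of $A_m$ and $A_{-m}$. We do not assume the conjecture made in \cite{Irie}.

The other tools are known. Our domains are thin in the same way as Hermann's. The upper bound uses the method of holomorphic spheres of Hofer-Viterbo \cite{HV}, in the form given by Liu-Tian \cite{LT} and Lu \cite{Lu}, who also applied it to closed toric manifolds \cite{Lu2}. Lattice width was proposed as a bound for the Gromov width in \cite{AHN}; see \cite{CW} for dimension four. The lower bound rests on estimates for Lagrangian products from \cite{AKO, AKP}. The estimate of \cite{AKO} was applied to domains in cotangent bundles of tori in \cite{ZZ}.

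The paper is arranged as follows. In Section 2 we describe closed Reeb orbits of toric domains by the functions $A_m$, and compute the lower part of the spectrum for a family of examples. In Section 3 we prove the two bounds for $c_\HZ$ and apply them to this family.

{\bf Conventions.}
Symplectic homology is taken with rational coefficients. A convex body is a compact convex set $K$ with nonempty interior, and $h_K$ denotes its support function. The standard basis of $\Z^n$ is $e_1,\ldots,e_n$. The Hofer-Zehnder capacity of a compact domain means that of its interior.

\section{Lattice vectors and closed orbits}

\subsection{Toric domains and lattice width}

Define $\mu: \C^n \to (\R_{\ge 0})^n$ by $\mu(z):=(\pi|z_1|^2, \ldots, \pi|z_n|^2)$. For any $m \in \R^n$, let $A_m(x):= \sum_j m_j x_j$.

\begin{defn}
Let $\mathscr{S}^n$ be the collection of sets
\[
\Omega = \{0\} \cup \{ x \in (\R_{\ge 0})^n \setminus \{0\} \mid N_\Omega(x) \le 1\},
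\]
where $N_\Omega$ is a smooth positive function on $(\R_{\ge 0})^n \setminus \{0\}$, homogeneous of degree one. For any $\Omega \in \mathscr{S}^n$, we have a star-shaped domain $X_\Omega:= \mu^{-1}(\Omega)$.
\end{defn}

Convexity of $\Omega$ as a subset of $\R^n$ (``weak convexity'' in \cite{Irie}) does not imply convexity of $X_\Omega$.

\begin{defn}
For any compact set $K \subset \R^n$ with nonempty interior and any $m \in \R^n$, let
\[
w_m(K):= \max_K A_m - \min_K A_m, \qquad w(K):= \min_{m \in \Z^n \setminus \{0\}} w_m(K).
\]
The number $w(K)$ is the \emph{lattice width} of $K$. We say that $m$ is \emph{mixed} if it has both a positive entry and a negative entry.
\end{defn}

\subsection{Actions and mean indices}

Let $\Omega \in \mathscr{S}^n$ and $\nu:= \nabla N_\Omega$. The Reeb flow on $\del X_\Omega$ is the restriction of the Hamiltonian flow of $N_\Omega \circ \mu$, which is
\begin{equation}\label{flow}
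(z_j)_j \mapsto \big( e^{2\pi i t \nu_j(\mu(z))} z_j \big)_j.
\end{equation}
For any closed orbit $\gamma$, let $\hat{\imath}(\gamma)$ denote its mean Conley-Zehnder index. For any $I \subset \{1,\ldots,n\}$, let $\R^I$ denote the span of $\{e_j\}_{j \in I}$.

\begin{lem}\label{lem_orbit}
Suppose that $\Omega \in \mathscr{S}^n$ is convex, and let $\gamma$ be a closed Reeb orbit on $\del X_\Omega$ of action $T$.
\begin{itemize}
\item[(i):] There exist $I \subset \{1,\ldots,n\}$ and $m \in \Z^n$ such that $T= \max_{\Omega \cap \R^I} A_m$.
\item[(ii):] If $\delta>0$ and $(\delta, \ldots, \delta) \in \Omega$, then $T \ge \delta \, \hat{\imath}(\gamma)/2$.
\end{itemize}
\end{lem}
\begin{proof}
Take a point $z$ on $\gamma$, set $x:=\mu(z)$, and write $\nu$ for $\nu(x)$. Since $N_\Omega$ is convex and homogeneous,
\begin{equation}\label{support}
A_\nu(x)=1, \qquad A_\nu(y) \le 1 \quad (y \in \Omega).
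\end{equation}

(i): Let $I:=\{j \mid x_j>0\}$. By (\ref{flow}), $T\nu_j \in \Z$ for any $j \in I$. Set $m_j:=T\nu_j$ for $j \in I$, and $m_j:=0$ otherwise. Then $A_m = T A_\nu$ on $\R^I$, and the claim follows from (\ref{support}).

(ii): The derivative of (\ref{flow}) at $z$ is $R_t (1+tB)$, where
\[
R_t:= \mathrm{diag}(e^{2\pi i t \nu_j}), \qquad Bv:= \big(2\pi i \, d(\nu_j \circ \mu)_z(v) \, z_j\big)_j.
\]
Since $d\mu_z \circ B=0$, we have $B^2=0$. Thus every eigenvalue of $1+tB$ is $1$, and this path has mean index zero. The mean index of paths of symplectic matrices is a quasimorphism. Hence the mean index of $(R_t(1+tB))_{0 \le t \le kT}$ differs from $2kT \sum_j \nu_j$ by an amount bounded in $k$.

Along $\del X_\Omega$, the linearized flow preserves the contact structure, the Reeb vector field and the radial vector field. The two vector fields do not contribute to the mean index, so $\hat{\imath}(\gamma) = 2T \sum_j \nu_j$. Now apply (\ref{support}) to $y=(\delta,\ldots,\delta)$.
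\end{proof}

The next inequality is the counterpart of a bound which Irie proved for his combinatorial capacities (\cite{Irie} Section 3.3). We include a short proof.

\begin{prop}\label{prop_GH}
If $\Omega \in \mathscr{S}^n$ is convex and contains $(\delta,\ldots,\delta)$, then $c^\GH_k(X_\Omega) \ge k\delta$ for any $k \ge 1$.
\end{prop}
\begin{proof}
Take nondegenerate star-shaped domains $X_l$ converging to $X_\Omega$ in $C^\infty$. By \cite{GH} Theorem 1.1, $c^\GH_k(X_l)$ converges to $c^\GH_k(X_\Omega)$, and it is the action of an orbit $\gamma_l$ with $\CZ(\gamma_l)=2k+n-1$. Since $|\CZ(\gamma_l) - \hat{\imath}(\gamma_l)| \le n-1$, we have $\hat{\imath}(\gamma_l) \ge 2k$. A subsequence of $(\gamma_l)_l$ converges to a closed orbit $\gamma$ on $\del X_\Omega$. Its action is $c^\GH_k(X_\Omega)$, and $\hat{\imath}(\gamma) \ge 2k$ by continuity of the mean index. We conclude by Lemma \ref{lem_orbit} (ii).
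\end{proof}

\subsection{A family of examples}

Let
\[
S:= \{ x \in (\R_{\ge 0})^n \mid -3 \le x_1-x_2 \le 2 \}.
\]
Fix a smooth, convex, nondecreasing function $\varphi: \R \to \R_{\ge 0}$ which vanishes on $(-\infty, 1/2]$ and satisfies $\varphi(1)=1$. For any $L \ge 10$, define
\begin{align*}
\Phi_L(x)&:= \varphi\Big(\frac{x_1-x_2}{2}\Big) + \varphi\Big(\frac{x_2-x_1}{3}\Big) + \varphi\Big(\frac{x_1+\cdots+x_n}{2nL}\Big), \\
\Omega_L&:= \{ x \in (\R_{\ge 0})^n \mid \Phi_L(x) \le 1\}.
\end{align*}
The set $\Omega_L$ is compact and convex. Since $\Phi_L$ is convex and $\Phi_L(0)=0$, its radial derivative is positive on $\{\Phi_L=1\}$. Therefore $\Omega_L \in \mathscr{S}^n$. Moreover
\begin{equation}\label{sandwich}
S \cap [0,L]^n \subset \Omega_L \subset S.
\end{equation}
Indeed, on $S \cap [0,L]^n$ the third term of $\Phi_L$ vanishes, one of the first two vanishes, and the other is at most $1$. The second inclusion holds because $\varphi>1$ on $(1,\infty)$.

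\begin{prop}\label{prop_spec}
For any $L \ge 10$, we have $\spec(X_{\Omega_L}) \subset 2\Z \cup 3\Z \cup [L,\infty)$.
\end{prop}
\begin{proof}
Let $T \in \spec(X_{\Omega_L})$, and take $I$ and $m$ as in Lemma \ref{lem_orbit} (i). Consider
\[
V:= \{0, 2e_1, 3e_2\} \cap \R^I, \qquad W:=\{e_1+e_2, e_3, \ldots, e_n\} \cap \R^I.
\]
Every point of $S \cap \R^I$ is a convex combination of elements of $V$ plus a nonnegative combination of elements of $W$.

Suppose that $A_m(v)>0$ for some $v \in W$. Then $A_m(v) \ge 1$, as it is an integer. Since $Lv \in \Omega_L \cap \R^I$ by (\ref{sandwich}), we get $T \ge L$.

Otherwise the maximum of $A_m$ on $S \cap \R^I$ is attained on $V$. By (\ref{sandwich}) we have $V \subset \Omega_L \cap \R^I \subset S \cap \R^I$. Hence $T= \max_V A_m \in 2\Z \cup 3\Z$.
\end{proof}

\section{The Hofer-Zehnder capacity}

\subsection{Definition and known properties}

Let us call a smooth function on a symplectic manifold \emph{slow} if its Hamiltonian flow has no nonconstant periodic orbit of period at most $1$. For any open set $U \subset \C^n$, the capacity $c_\HZ(U)$ is the supremum of $\max H$ over all slow $H \in C^\infty_c(U, \R_{\ge 0})$ which are equal to $\max H$ on a nonempty open set. It is monotone under symplectic embeddings and homogeneous of degree two, and $c_\HZ(\{\pi|z_1|^2<a\})=a$; see \cite{HZ}.

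We use two further results. The first is Clarke's dual description of the capacity of a convex body; see \cite{AO} Proposition 2.1. The version with exponent one stated here follows from the version with exponent two by the Cauchy-Schwarz inequality.

\begin{thm}\label{thm_Clarke}
For any convex body $C \subset \R^{2n}$,
\[
c_\HZ(C) \ge \frac{1}{4} \inf_z \Big( \int_0^1 h_C(\dot{z}) \, dt \Big)^2,
\]
where $z$ runs over the $W^{1,2}$-loops in $\R^{2n}$ enclosing symplectic area $1$.
\end{thm}

The second is a special case of \cite{Lu} Theorem 1.10, which builds on \cite{HV, LT}.

\begin{thm}\label{thm_Lu}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension at least four, and $D \subset M$ a closed connected symplectic submanifold of codimension two. Suppose that the genus zero Gromov-Witten invariant $\langle [\mathrm{pt}], [D], \alpha \rangle_F$ is nonzero for some $F \in H_2(M;\Z)$ and $\alpha \in H_*(M)$. Let $H \in C^\infty(M, \R_{\ge 0})$ be slow, vanish near $D$, and be equal to $\max H$ on a nonempty open set. Then $\max H \le \omega(F)$.
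\end{thm}

\begin{rem}
In \cite{Lu} it is also required that $0$ and $\max H$ be isolated among the critical values of $H$. This is no restriction. Take regular values $s_0<s_1$ close to $0$ and $\max H$ respectively. Replace $H$ by $f \circ H$, where $f(0)=0$, $0 \le f' \le 1$, and $f'$ is positive exactly on $(s_0,s_1)$. The new function is slow, and its maximum can be made arbitrarily close to $\max H$.
\end{rem}

\subsection{The upper bound}

\begin{prop}\label{prop_slab}
Let $m \in \Z^n$ be primitive and mixed. For any $a<b$,
\[
c_\HZ \big( \{ z \in \C^n \mid a< A_m(\mu(z)) < b \} \big) \le b-a.
\]
\end{prop}
\begin{proof}
Let $H \not\equiv 0$ be a function as in the definition of $c_\HZ$, and let $K:= \mu(\mathrm{supp}\, H)$. We must show $\max H \le b-a$. After shrinking the interval slightly, we may assume that $a,b \ne 0$, while still $a<A_m<b$ on $K$. We will embed a neighborhood of $\mu^{-1}(K)$ into a closed toric manifold to which Theorem \ref{thm_Lu} applies.

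{\bf Step 1: a fan.}
Define affine functions
\[
\ell_+:= b-A_m, \qquad \ell_-:= A_m-a, \qquad \ell_\infty:= R- (x_1+\cdots+x_n),
\]
and let $P_R:= \{ x \in (\R_{\ge 0})^n \mid \ell_+, \ell_-, \ell_\infty \ge 0\}$. Since $a,b \ne 0$, the hyperplanes $\{\ell_\pm=0\}$ are transverse to all faces of the orthant. Since $m$ is mixed, both of them meet the open orthant. It follows that, for all sufficiently large $R$, the set $P_R$ is a simple polytope whose normal fan $\Delta$ does not depend on $R$. The rays of $\Delta$ are generated by $m$, $-m$, $(-1,\ldots,-1)$, and those $e_j$ for which $\{x_j=0\}$ defines a facet.

By \cite{CLS} Theorem 11.1.9, a sequence of star subdivisions turns $\Delta$ into a smooth fan $\Delta'$ which contains every smooth cone of $\Delta$. The primitive generator $v$ of a new ray lies in the relative interior of a non-smooth cone $\sigma_v \in \Delta$. Let us write $v = \sum_{u} \lambda_{v,u} u$, where $u$ runs over the primitive generators of $\sigma_v$ and $\lambda_{v,u}>0$. As $\sigma_v$ is not smooth,
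\begin{itemize}
\item[(a):] some generator of $\sigma_v$ is different from $e_1,\ldots,e_n$;
\item[(b):] some generator of $\sigma_v$ is different from $\pm m$.
\end{itemize}
For (b), note that $\sigma_v$ has at least two generators and cannot contain both $m$ and $-m$.

Each star subdivision corresponds to cutting off a face of the polytope at a small depth. Let $\ell_u$ denote the affine function which defines the facet of $P_R$ with inward normal $u$. We obtain a Delzant polytope $P \subset P_R$ with normal fan $\Delta'$, whose new facets are defined by
\begin{equation}\label{newfacet}
\ell_v= \sum_u \lambda_{v,u} \ell_u - \eta_v.
\end{equation}
The constants $\eta_v \in (0,1)$ can be taken arbitrarily small, and the coefficients $\lambda_{v,u}$ do not depend on $R$.

{\bf Step 2: choice of the constants.}
Since $m$ is mixed, there exists $\zeta \in (\R_{>0})^n$ with $A_m(\zeta)=0$. Fix $y \in K$. For $s>0$, set
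\[
x^*:= y+s\zeta, \qquad R:= x^*_1+\cdots+x^*_n+s.
\]
Then $\ell_\pm(x^*) = \ell_\pm(y)>0$, while $\ell_\infty(x^*)$ and all coordinates of $x^*$ tend to $\infty$ as $s \to \infty$. By (b) and (\ref{newfacet}), so does $\ell_v(x^*)$ for every new ray $v$, uniformly in $\eta_v$.

Let $\mathscr{L}$ be the set of affine functions which define the facets of $P$. We fix $s$ so large that Step 1 applies, that $\ell_\infty>0$ on $K$, and that
\begin{equation}\label{far}
\ell(x^*) > b-a \qquad (\ell \in \mathscr{L} \setminus \{\ell_+,\ell_-\}).
\end{equation}
By (a), the sum in (\ref{newfacet}) is positive on $K$. We take the $\eta_v$ so small that every $\ell_v$ is positive on $K$.

Let $(M,\omega)$ be the projective toric manifold with moment polytope $P$. For each $\ell \in \mathscr{L}$ let $D_\ell$ be the corresponding toric divisor, and let $D_\pm:=D_{\ell_\pm}$. Consider the subset of $(\R_{\ge 0})^n$ on which every $\ell \in \mathscr{L}$ other than the coordinate functions is positive. It contains $K$. By Delzant's construction, its preimage in $\C^n$ is symplectomorphic to its preimage in $M$. Hence $H$ extends by zero to a slow function on $M$ which vanishes near $D_+$.

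{\bf Step 3: a Gromov-Witten invariant.}
The class $[\omega]$ is Poincar\'e dual to $\sum_{\ell \in \mathscr{L}} \ell(x^*) [D_\ell]$. Let $M_0$ be the complement of all $D_\ell$ with $\ell \ne \ell_\pm$. It is the toric variety of the fan whose only rays are generated by $m$ and $-m$, so $M_0 \cong \C P^1 \times (\C^*)^{n-1}$. Each sphere $\C P^1 \times \{\mathrm{pt}\}$ meets each of $D_\pm$ once and transversally. Its class $F$ therefore satisfies
\[
\omega(F)= \ell_+(x^*)+\ell_-(x^*) = b-a.
\]

Fix a point $q$ in the open orbit $(\C^*)^n \subset M$. Consider a genus zero stable holomorphic map in the class $F$ whose image contains $q$, and let $f$ be a nonconstant component through $q$. The image of $f$ is not contained in any $D_\ell$, so the intersection numbers $d_\ell:= [f] \cdot D_\ell$ are nonnegative. Moreover
\[
\sum_{\ell \in \mathscr{L}} d_\ell \, \ell(x^*) = \omega([f]) \le b-a.
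\]
By (\ref{far}), $d_\ell=0$ unless $\ell = \ell_\pm$. By positivity of intersections, $f$ maps into $M_0$, so it covers the sphere $\C P^1 \times \{\mathrm{pt}\}$ through $q$. Comparing areas, we see that $f$ has degree one and that there is no other nonconstant component.

Thus there is exactly one stable map in the class $F$ with three marked points mapped to $q$, $D_+$ and $D_-$. (These constraints are pairwise disjoint, so no constant component occurs.) It is an embedded sphere with trivial holomorphic normal bundle. Hence it is regular, and the constraints are cut out transversally. We obtain $\langle [\mathrm{pt}], [D_+], [D_-] \rangle_F=1$, and Theorem \ref{thm_Lu} gives $\max H \le b-a$.
\end{proof}

\subsection{The lower bound}

Let $K \subset \R^n$ be a convex body, and let $\|\cdot\|$ be the norm whose unit ball is $K-K$. Set $\kappa:=1/2$ if $K$ has a center of symmetry, and $\kappa:=1$ otherwise. The following elementary lemma is of the kind used in \cite{AKO, AKP}.

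\begin{lem}\label{lem_cover}
Any closed polygon of $\|\cdot\|$-length $l$ is contained in a translate of $\kappa l K$.
\end{lem}
\begin{proof}
Write the successive edges as $t_i(p_i-q_i)$, where $p_i,q_i \in K$, $t_i \ge 0$ and $\sum_i t_i=l$. If $y_0$ is the initial vertex, the $j$-th vertex is
\[
\Big( y_0 - \sum_i t_i q_i \Big) + \sum_{i \le j} t_i p_i + \sum_{i>j} t_i q_i.
\]
The first term does not depend on $j$, and the remaining sum lies in $lK$. This proves the case $\kappa=1$.

Suppose that $K$ is centrally symmetric. Take points $y,y'$ which divide the polygon into two arcs of length $l/2$. Every point $p$ of the polygon satisfies
\[
\| p - (y+y')/2 \| \le (\|p-y\|+\|p-y'\|)/2 \le l/4.
\]
Since $(l/4)(K-K)$ is a translate of $(l/2)K$, we are done.
\end{proof}

\begin{prop}\label{prop_lower}
For any convex body $K \subset (\R_{\ge 0})^n$, we have $c_\HZ(\mu^{-1}(\inte K)) \ge w(K)/2\kappa$.
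\end{prop}
\begin{proof}
Let $w:=w(K)$. Action-angle coordinates identify $\mu^{-1}(\inte K)$ with $\inte K \times \R^n/\Z^n$. Consider the symmetric convex body
\[
B:= \{ \theta \in \R^n \mid w_\theta(K) \le w/2 \}.
\]
It is $w/2$ times the polar of $K-K$, so $h_B = (w/2) \|\cdot\|$. If $\theta, \theta' \in \inte B$, then $w_{\theta-\theta'}(K)<w$, thus $\theta-\theta' \notin \Z^n \setminus \{0\}$. Hence the interior of the Lagrangian product $K \times B$ embeds symplectically into $\mu^{-1}(\inte K)$. It remains to estimate $c_\HZ(K \times B)$.

Let $z=(\xi,\eta)$ be a loop in $\R^n \times \R^n$ enclosing area $1$, so that $|\int \langle \eta, \dot{\xi} \rangle \, dt|=1$. By density we may assume that $z$ is piecewise linear. Let
\[
l:= \int_0^1 \|\dot{\eta}\| \, dt, \qquad l':= \int_0^1 h_K(\dot{\xi}) \, dt.
\]
By Lemma \ref{lem_cover}, each of $\eta$ and $-\eta$ lies in a translate of $\kappa l K$. Since $\int \dot{\xi} \, dt=0$, translating $\eta$ does not change $\int \langle \eta, \dot{\xi} \rangle \, dt$. Therefore $1 \le \kappa l l'$, and
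\[
\Big( \int_0^1 h_{K \times B}(\dot{z}) \, dt \Big)^2 = \Big( l' + \frac{wl}{2} \Big)^2 \ge 2wll' \ge \frac{2w}{\kappa}.
\]
Theorem \ref{thm_Clarke} now gives $c_\HZ(K \times B) \ge w/2\kappa$.
\end{proof}

\subsection{Comparison with spectral capacities}

\begin{thm}\label{thm_width}
For any $\Omega \in \mathscr{S}^n$, the following holds.
\begin{itemize}
\item[(i):] $c_\HZ(X_\Omega) \le w(\Omega)$.
\item[(ii):] If $\Omega$ is convex, then $c_\HZ(X_\Omega) \ge w(\Omega)/2$.
\item[(iii):] If $\Omega$ contains a centrally symmetric convex body of lattice width $w(\Omega)$, then $c_\HZ(X_\Omega)=w(\Omega)$.
\end{itemize}
\end{thm}
\begin{proof}
(i): Take a primitive $m$ with $w_m(\Omega)=w(\Omega)$. If $m$ is mixed, apply Proposition \ref{prop_slab} with $a=\min_\Omega A_m$ and $b=\max_\Omega A_m$. Otherwise we may assume, after changing the sign of $m$, that all its entries are nonnegative. Take $j$ with $m_j \ge 1$. Since $0 \in \Omega$, we have $x_j \le A_m(x) \le w_m(\Omega)$ on $\Omega$. Hence the interior of $X_\Omega$ lies in the cylinder $\{\pi|z_j|^2 < w(\Omega)\}$.

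(ii) follows from Proposition \ref{prop_lower}, and (iii) follows from (i) and the same proposition.
\end{proof}

\begin{rem}
We do not know whether $c_\HZ(X_\Omega)=w(\Omega)$ for every convex $\Omega$. Assertion (ii) fails without convexity. Indeed, $\Omega$ may lie in $\{\min_j x_j \le 1\}$ and contain arbitrarily long segments on all coordinate axes. Then $w(\Omega)$ is arbitrarily large, while for concave $\Omega$ of this form $c_\HZ(X_\Omega) \le n$ by \cite{GH} Theorem 1.14 and the agreement of capacities on monotone toric domains \cite{GHR, CGH}.
\end{rem}

We can now answer the two questions in the introduction.

\begin{cor}\label{cor_main}
For any $n \ge 2$ and $L \ge 10$, the star-shaped domain $X:=X_{\Omega_L} \subset \C^n$ has the following properties.
\begin{itemize}
\item[(i):] $c_\HZ(X)=5$ and $5 \notin \spec(X)$. In particular, $c_\HZ(X) \ne c(X)$ for every spectral capacity $c$.
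\item[(ii):] Each of $c^\GH_1(X)$, $c_\SH(X)$ and $e(X)$ is at least $L$.
\item[(iii):] Any star-shaped domain $X'$ which is sufficiently $C^\infty$-close to $X$ satisfies $c_\HZ(X') \notin \spec(X')$. In particular, this occurs for nondegenerate domains.
\end{itemize}
\end{cor}
\begin{proof}
(i): By (\ref{sandwich}), $w(\Omega_L) \le w_{e_1-e_2}(\Omega_L) \le 5$. Consider the parallelotope
\[
Q:= \{ x \in \R^n \mid -3 \le x_1-x_2 \le 2, \ \ 3 \le x_2 \le 8, \ \ 0 \le x_j \le 5 \ \ (j \ge 3) \}.
\]
It is contained in $S \cap [0,10]^n$, hence in $\Omega_L$. It is a translate of the image of $[0,5]^n$ by an element of $GL_n(\Z)$, so it is centrally symmetric and $w(Q)=5$. Therefore $w(\Omega_L)=5$, and $c_\HZ(X)=5$ by Theorem \ref{thm_width} (iii). On the other hand, $5 \notin \spec(X)$ by Proposition \ref{prop_spec}.

(ii): Since $(L,\ldots,L) \in \Omega_L$, Proposition \ref{prop_GH} gives $c^\GH_1(X) \ge L$. For any star-shaped domain one has $c^\GH_1 \le c_\SH$; see \cite{GHR}. Finally, $X$ contains the Lagrangian torus $\mu^{-1}(L,\ldots,L)$, and every disk with boundary on this torus has area in $L\Z$. Hence $e(X) \ge L$ by Chekanov's theorem \cite{Chekanov}.

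(iii): Suppose that $X_l \to X$ in $C^\infty$ and $c_\HZ(X_l) \in \spec(X_l)$ for all $l$. Monotonicity and homogeneity imply $c_\HZ(X_l) \to 5$. A subsequence of the corresponding closed orbits converges to a closed orbit on $\del X$ of action $5$. This contradicts (i).
\end{proof}

\end{document}
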